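\documentclass{article}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\K}{{\mathcal K}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\lwow}{L_{\omega_1,\omega}}
\newcommand{\aaq}{{\rm aa}}
\newcommand{\restr}{{\upharpoonright}}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\pcl}{pcl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\rk}{R}
\newenvironment{pf}{\noindent{\bf Proof:} }{\hspace{3mm}$\Box$\medskip}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{\Large RANK FUNCTIONS AND THE ABSOLUTENESS OF $\aleph_1$-CATEGORICITY IN $\lwow$}
\author{Claude}
\date{Autonomous unpublished manuscript}
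\maketitle

\begin{abstract}
We prove in ZFC that if a complete countable theory has exactly one atomic model of cardinality $\aleph_1$, then its class of atomic models is $\omega$-stable. This was known assuming either $2^{\aleph_0}<2^{\aleph_1}$ \cite{sh87a} or the existence of an atomic model of cardinality $(2^{\aleph_0})^+$ \cite{bls24}. The proof uses a rank on the types with uncountably many extensions, and the topology of the space of extensions of a type of least rank. As a consequence, $\aleph_1$-categoricity of a sentence of $\lwow$ is a $\Sigma^1_2$ property, and so is absolute. This settles the problem posed in \cite{baldabs}.
\end{abstract}

\section{\large\textnormal{INTRODUCTION}}

Categoricity in $\aleph_1$ is defined by quantifying over uncountable structures and the maps between them, so one might expect it to depend on the ambient set theory. For countable first-order theories it does not. Morley showed that it implies $\omega$-stability, and Baldwin and Lachlan characterized it by conditions on countable models. Not far beyond first-order logic, the situation changes. Shelah \cite{sh88} found an abstract elementary class, axiomatizable with the quantifier ``there exist uncountably many,'' that is $\aleph_1$-categorical under ${\rm MA}_{\aleph_1}$ and has $2^{\aleph_1}$ models of cardinality $\aleph_1$ if $2^{\aleph_0}<2^{\aleph_1}$ (see also \cite{frko}). Whether anything similar can happen for a sentence of $\lwow$ is a long-standing question, discussed at length in \cite{baldabs}.

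The question reduces to one about the atomic models of a first-order theory, and the missing step has been the analogue of Morley's. Shelah \cite{sh48, sh87a} proved that an $\aleph_1$-categorical atomic class is $\omega$-stable provided $2^{\aleph_0}<2^{\aleph_1}$. In ZFC, Baldwin, Laskowski and Shelah \cite{bls16} showed that pseudo-minimal types are dense in such a class, and Laskowski and Shelah \cite{lash} showed that there are only countably many types over the pseudo-closure of a finite set. The closest result that we know of is in \cite{bls24}, where $\omega$-stability is derived from $\aleph_1$-categoricity together with a model of cardinality $(2^{\aleph_0})^+$.

We here remove the additional hypotheses: {\it every $\aleph_1$-categorical atomic class is $\omega$-stable} (Theorem~\ref{main}). It follows that {\it $\aleph_1$-categoricity is absolute for arbitrary sentences of $\lwow$} (Theorem~\ref{absolute}). Part of our argument resembles Lieberman's treatment of Galois types \cite{lieb}. There, types over small domains serve as formulas and generate a topology, a family of at most $\lambda$ extensions is regarded as negligible, and a rank leads to a quasi-unique extension property. The theorems of \cite{lieb} assume amalgamation, which we do not have, but analogous notions make sense with finite domains and $\lambda=\aleph_0$. If $\omega$-stability fails, we obtain a perfect space of types that carries a symmetric notion of independence. We then build two uncountable models that differ in the way the realized types are distributed in this space.

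\section{\large\textnormal{PRELIMINARIES}}

Background on atomic classes can be found in \cite{baldwinbk}. Let $T$ be a complete theory in a countable language that has an uncountable atomic model, and let $\K$ be the class of its atomic models, ordered by elementary submodel. A {\it model} is a member of $\K$. Tuples are finite, and are treated as sets when convenient. By a {\it type} over a subset $A$ of a model we always mean a complete type $\tp(e/A)$ such that $Ae$ is atomic. We write $S_n(A)$ for the set of such $n$-types, and $S(A)$ for $\bigcup_nS_n(A)$.

\begin{defn} The class $\K$ is {\it $\aleph_1$-categorical} if it has exactly one model of cardinality $\aleph_1$ up to isomorphism. It is {\it $\omega$-stable} if $S(M)$ is countable for every countable model $M$.\end{defn}

We use the following classical facts without comment. Every finite elementary map between countable models extends to an isomorphism, and every countable atomic set embeds in a countable model. Over a finite subset of a model there are countably many types, all realized in that model. To {\it move $b$ over $A$}, for $A$ finite, is to replace $b$ by a tuple with the same type over $A$. By homogeneity, one may instead keep $b$ fixed and move the other tuples under discussion. A {\it filtration} of a model $N$ of cardinality $\aleph_1$ is a continuous elementary chain $(N_\delta\,|\,\delta<\omega_1)$ of countable models with union $N$.

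Let $M$ be a countable model. For a type $t$ over a finite subset of $M$, let $[t]$ be the set of its extensions in $S(M)$. These sets form a countable clopen basis for a Polish topology. The union of an increasing sequence of types whose domains exhaust $M$ is again a member of $S(M)$.

For $B\subseteq M$ finite, a subset of $S_n(M)$ or of $S_n(M)^2$ is {\it $B$-invariant} if it is invariant under $\Aut(M/B)$. A closed $B$-invariant $C\subseteq S_n(M)$ is determined by a countable list, namely the list of all $\tp(e,b,B)$ with $\tp(e/M)\in C$ and $b$ a tuple from $M$. Indeed, by homogeneity, a type is in $C$ exactly when all of its finite restrictions are on the list. Hence $C$ has a canonical copy $C(M',B')$ for each countable model $M'$ and each $B'\subseteq M'$ with $\tp(B')=\tp(B)$. The statement ``$\tp(e/M')\in C(M',B')$'' is expressible in $\lwow$, with a predicate for $M'$. The same holds for closed subsets of $S_n(M)^2$, using lists of pairs, and for differences of closed sets. In forcing extensions we interpret these sets by their lists. This does not affect inclusions, interiors, closures, or the countability of a closed set.

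We will need the pseudo-closure operator of \cite{bls16}.

\begin{defn} Let $A$ be finite. We write $u\in\pcl(A)$ if, in a countable model containing $Au$, every elementary submodel that contains $A$ contains $u$. For infinite $A$, $\pcl(A)$ is the union of the sets $\pcl(A_0)$ with $A_0\subseteq A$ finite.\end{defn}

Whether $u\in\pcl(A)$ depends only on the type of $uA$. It is immediate that $\pcl$ is a closure operator and that elementary submodels are closed. Since there is an uncountable model, there are elements outside $\pcl(\emptyset)$. If $A$ is finite and $c\notin\pcl(A)$, then any tuple $b$ can be moved over $A$ so that $c\notin\pcl(Ab)$: move it into a submodel that contains $A$ and omits $c$.

Categoricity will be used in two ways. The first is elementary.

\begin{lemma}\label{stack} Let $\K$ be $\aleph_1$-categorical, let $M\prec M'$ be countable, and let $(N_\delta)$ be a filtration of a model $N$. For a club of $\delta$ there is an elementary embedding $f:M'\to N$ with $f[M]=N_\delta$.\end{lemma}
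\begin{pf} We may assume $M'\neq M$. Build a continuous chain $(M_\alpha\,|\,\alpha<\omega_1)$ with $(M_{\alpha+1},M_\alpha)\cong(M',M)$ for all $\alpha$. An isomorphism of its union with $N$ takes $M_\delta$ onto $N_\delta$ for a club of $\delta$.\end{pf}

The second involves stationary logic. The formula $\aaq\,s\,\varphi(s)$ says that $\varphi$ holds for a club of countable subsets $s$ of the universe. The completeness theorem for $\lwow(\aaq)$, due to Barwise, Kaufmann and Makkai \cite{bkm}, gives the following theorem of ZFC (see also \cite{bala}).

\begin{fact}\label{bkmfact} The set of codes of satisfiable sentences of $\lwow(\aaq)$ is $\Sigma^1_1$, and every satisfiable sentence has a model of cardinality at most $\aleph_1$. In particular, satisfiability is absolute for forcing extensions.\end{fact}

Being an uncountable atomic model of $T$ is expressible in this logic, so we have:

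\begin{cor}\label{transfer} Let $\K$ be $\aleph_1$-categorical, and let $\psi$ be a sentence of $\lwow(\aaq)$ in a countable expansion of the language. If in some forcing extension $\psi$ holds in an expansion of an uncountable model, then $\psi$ holds in an expansion of the model of cardinality $\aleph_1$.\end{cor}

The use of forcing and completeness to produce atomic models in ZFC follows \cite{bls16} and \cite{bala}. We will force three times, and we close this section with what the three constructions have in common.

\begin{defn}\label{defnew} A {\it novelty relation} over a tuple $a$ is a relation ``$z$ is new over $A$,'' between tuples $z$ of a fixed length and finite sets $A\supseteq a$, that depends only on $\tp(zA/a)$ and satisfies:
\begin{enumerate}
\item Some tuple is new over $a$.
\item If $z$ is new over $A$, then $z\not\subseteq A$, and $z$ is new over every $A'$ with $a\subseteq A'\subseteq A$.
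\item If $z$ is new over $A$, any tuple $b$ can be moved over $A$ so that $z$ is new over $Ab$.
\end{enumerate}\end{defn}

Given such a relation, order $\omega_1\times\QQ$ lexicographically and add a least element $0$. Call the points of this order {\it levels}, and give each level a countably infinite supply of variables. A tuple of variables on level $0$ is reserved for $a$. On every other level a tuple of variables, of the same length as $z$, is designated as the {\it pivot}. A {\it condition} is an isolated complete type $\sigma$ in finitely many variables that extends $\tp(a)$ and has the following property: for each nonzero level used by $\sigma$, the pivot of that level occurs in $\sigma$ and is new over the variables of $\sigma$ of lower level. Conditions are ordered by extension.

Distinct variables may name the same element, and level $0$ always counts as used. We identify a condition with a realization of it. A variable is {\it below $\delta$} if its level is in $\{0\}\cup(\delta\times\QQ)$, and $\sigma\restr\delta$ is the restriction of $\sigma$ to such variables.

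\begin{lemma}\label{insert}[Insertion] Let $A$ consist of the variables of a condition $\sigma$ up to and including some level. Any tuple $b$ can be moved over $A$ so that every later pivot of $\sigma$ is new over $b$ together with the variables of lower level.\end{lemma}
\begin{pf} Treat the later pivots in increasing order, each time moving $b$ over the variables of lower level. No step disturbs the preceding ones.\end{pf}

Suppose we are given conditions $\sigma_\alpha$ for all large $\alpha<\omega_1$. By Fodor's lemma there are a condition $\rho$ and an uncountable set $S$ such that $\sigma_\alpha\restr\alpha=\rho$ for $\alpha\in S$, and $\sigma_\alpha$ lies below $\beta$ whenever $\alpha<\beta$ are in $S$. We say that these conditions are {\it aligned over $\rho$}.

\begin{prop}\label{chain} The order of conditions is ccc. A generic filter is the elementary diagram of a model $N$ of cardinality $\aleph_1$, and the sets $N_\delta$ of elements named below $\delta$ form a filtration of $N$.\end{prop}
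\begin{pf} If $\sigma_\alpha$ and $\sigma_\beta$ are aligned over $\rho$, with $\alpha<\beta$, Lemma~\ref{insert} inserts the first into the second, so they are compatible. By the same lemma, any type over $\sigma\restr\delta$ is realized in an extension of $\sigma$ by fresh variables on the last level of $\sigma\restr\delta$. This supplies Henkin witnesses inside each $N_\delta$. Finally, a pivot can be added on any level beyond those of $\sigma$, so $N$ is uncountable.\end{pf}

\section{\large\textnormal{DIMENSION AND FORKING}}

From now until the end of Section~\ref{secmain}, we assume that $\K$ is $\aleph_1$-categorical.

Following \cite{bls16}, call an element $c$ {\it minimal} over a tuple $a$ if $c\in\pcl(Bu)$ whenever $B\supseteq a$ is finite and $u\in\pcl(Bc)\setminus\pcl(B)$. We allow $c\in\pcl(a)$. An element minimal over $a$ is minimal over any larger tuple. For each $A\supseteq a$, the operator $\pcl(A\cup-)$ induces a pregeometry on the elements minimal over $a$. For tuples $\bar c$ of such elements we may therefore speak of independence over $A$ and of $\dim(\bar c/A)$. Dimension is additive, and does not increase when $A$ grows. Arguing as in Lemma~\ref{insert} with a basis of $\bar c$, we get:
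\begin{equation}\label{ext}\mbox{for finite $A$, any $b$ can be moved over $A$ so that }\dim(\bar c/Ab)=\dim(\bar c/A).\end{equation}

\begin{defn} Let $\bar d$ be a tuple of elements minimal over $a$. We say that $\bar d$ {\it dominates} $e$ over $a$ if, for every finite $B\supseteq a$ and every tuple $\bar c$ of elements minimal over $B$ such that $\bar c\bar d$ is independent over $B$, the tuple $\bar c$ is independent over $B\bar de$.\end{defn}

Domination persists when $a$ is enlarged. It also composes: if $\bar d\bar d'$ consists of elements minimal over $a$, $\bar d$ dominates $e$ over $a$, and $\bar d'$ dominates $e'$ over $a\bar de$, then $\bar d\bar d'$ dominates $ee'$ over $a$.

The next proposition is a variant of the density theorem of \cite{bls16}, and the invariant used in its proof is modeled on theirs.

\begin{prop}\label{dom} If $c\notin\pcl(a)$ and $e$ is any tuple, there is a tuple $a'\supseteq a$ such that $c\notin\pcl(a')$, $c$ is minimal over $a'$, and $c$ dominates $e$ over $a'$.\end{prop}
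\begin{pf} We may assume that $c$ is an entry of $e$. It suffices to find $a'\supseteq a$ with $c\notin\pcl(a')$ such that
$$c\in\pcl(Bu)\mbox{ for all finite }B\supseteq a'\mbox{ and all }u\in\pcl(Be)\setminus\pcl(B).$$
Minimality is then immediate. For domination, let $c_1\dots c_nc$ be independent over $B\supseteq a'$. If $c_i\in\pcl(Bc_{<i}e)$, then $c\in\pcl(Bc_{\leq i})$, which is impossible.

Suppose there is no such $a'$, and work in a countable model $M'$ containing $ae$. We build an increasing sequence of finite sets $A\supseteq a$, always keeping $c\notin\pcl(A)$, by alternating three operations. We add a Tarski--Vaught witness, taken from a submodel that contains $A$ and omits $c$. We add the next element $v$ of $M'$ if $c\notin\pcl(Av)$. And we add a set $Bu$ with $B\supseteq A$, $u\in\pcl(Be)\setminus\pcl(B)$ and $c\notin\pcl(Bu)$. The union is a model $M\prec M'$ such that:
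\begin{enumerate}
\item[(i)] $c\notin M$;
\item[(ii)] $c\in\pcl(Mu)$ for all $u\in\pcl(Me)\setminus M$;
\item[(iii)] every finite subset of $M$ lies in a finite $B\subseteq M$ with $M\cap\pcl(Be)\not\subseteq\pcl(B)$.
\end{enumerate}
These statements remain true in any extension of $M'$, since $\pcl(Me)\subseteq M'$. By Lemma~\ref{stack}, club many countable submodels of the model of cardinality $\aleph_1$ admit $c$ and $e$ satisfying (i)--(iii). By Corollary~\ref{transfer}, we will have a contradiction if we can force a filtration no member of which admits such $c$ and $e$.

Use Proposition~\ref{chain} with the novelty relation $z\notin\pcl(A)$ over $\emptyset$. Suppose that $\sigma$ contains $c$ and $e$ and forces (i)--(iii) for $N_\delta$. Let $\ell$ be the last level of $\sigma\restr\delta$. By (iii), some extension of $\sigma$ contains $B\supseteq\sigma\restr\delta$ and $u$, all below $\delta$, with $u\in\pcl(Be)\setminus\pcl(B)$. Keep only $\sigma$, $B$ and $u$. Rename $B$ by fresh variables on level $\ell$, and make $u$ the pivot of a level in $\{\delta\}\times\QQ$ that precedes all levels of $\sigma$ not below $\delta$. The result is a condition $\tau$ extending $\sigma$.

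Now $\tau$ forces $u\in\pcl(N_\delta e)\setminus N_\delta$. By (ii), some extension of $\tau$ contains a set $B'$ below $\delta$ with $c\in\pcl(B'u)$. Keep only $\sigma$, $B'$ and $u$, and rename $B'u$ by fresh variables on level $\ell$. Since $B'u$ lay beneath all the later pivots of $\sigma$, this is again a condition extending $\sigma$. It forces $c\in\pcl(N_\delta)=N_\delta$, contrary to (i).\end{pf}

In particular, there are a tuple $a_0$ and an element $c^*\notin\pcl(a_0)$ that is minimal over $a_0$. We fix them for the rest of the argument. It follows that types over models are finite-dimensional, in the following sense.

\begin{prop}\label{cover} Let $M$ be countable and $q\in S(M)$. There are a finite $a\subseteq M$ and, in some extension of $M$, a realization $e$ of $q$ and a tuple $\bar d$ that is independent over $M$ and dominates $e$ over $a$.\end{prop}
\begin{pf} Let $M^+$ be a countable model containing $a_0c^*$. By adding witnesses as above, and applying Proposition~\ref{dom} to each tuple in turn, we find $M^-\prec M^+$, containing $a_0$ and omitting $c^*$, such that $c^*$ dominates every tuple from $M^+$ over some finite subset of $M^-$. Build a continuous chain $(M_\alpha\,|\,\alpha<\omega_1)$ with $(M_{\alpha+1},M_\alpha,a_0,c_\alpha)\cong(M^+,M^-,a_0,c^*)$.

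Fix $\delta$. The elements $c_\alpha$, $\alpha\geq\delta$, are minimal over $a_0$ and independent over $M_\delta$. Since domination composes, induction on $\beta\geq\delta$ shows that every tuple from $M_\beta$ is dominated, over a finite subset of $M_\delta$, by finitely many $c_\alpha$ with $\delta\leq\alpha<\beta$. By Lemma~\ref{stack}, a copy of $q$ over some $M_\delta$ is realized in the union of the chain.\end{pf}

We now define forking by its effect on dimensions.

\begin{defn}\label{deffree} Let $B$ be finite. We say that $e$ is {\it free from $b$ over $B$} if, for every tuple $\bar c$ of elements minimal over $B$,
$$\dim(\bar c/Beb)=\dim(\bar c/Be)\quad\mbox{implies}\quad\dim(\bar c/Bb)=\dim(\bar c/B).$$
For $A\supseteq B$, we say that $\tp(e/A)$ {\it does not fork over $B$} if $e$ is free from $b$ over $B'$ for all finite $b,B'\subseteq A$ with $B\subseteq B'$.\end{defn}

Freeness depends only on the type of $ebB$. Nonforking is preserved when $B$ is enlarged or $A$ is shrunk, and a type forks over $B$ only if one of its finite restrictions does.

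\begin{lemma}\label{free} Let $B$ be finite.
\begin{enumerate}
\item If $e$ is free from $b$ over $B$, and $\bar c$ is a tuple of elements minimal over $B$ that is independent over $B$, then $b$ can be moved over $Be$ so that $\bar c$ is independent over $Bb$.
\item If $e$ is free from $b$ over $B$ and $e'$ is free from $b$ over $Be$, then $ee'$ is free from $b$ over $B$.
\item If $\bar d$ dominates $e$ over $B$ and is independent over $Bb$, then $e$ is free from $b$ over $B$.
\end{enumerate}\end{lemma}
\begin{pf} The first part follows from (\ref{ext}), and the second from the definition. For the third, suppose that $\dim(\bar c/Beb)=\dim(\bar c/Be)=k$. After moving $\bar c$ over $Beb$, we may assume that $\dim(\bar c/Beb\bar d)=k$. By domination,
$$k\leq\dim(\bar c/Bb\bar d)\leq\dim(\bar c/B\bar d)=\dim(\bar c/B\bar de)\leq k.$$
So $\bar c\bar d$ has dimension $k+|\bar d|$ both over $B$ and over $Bb$. In the sum $\dim(\bar c/B)+\dim(\bar d/B\bar c)$, neither term can increase when $b$ is added to the base. Hence neither decreases.\end{pf}

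From Proposition~\ref{cover} and the last part of the lemma, we have:

\begin{prop}\label{locchar}[Local Character] Every type over a countable model does not fork over some finite subset of that model.\end{prop}

\section{\large\textnormal{RANK AND QUASI-UNIQUE EXTENSION}}

Fix a countable model $M$. A type $t$ over a finite subset of $M$ is {\it large} if $[t]$ is uncountable. By homogeneity, this notion makes sense over finite subsets of any model. Restrictions of a large type are large, and a large type has a large extension to every larger finite set. Of course, large types exist just in case $\K$ is not $\omega$-stable.

As in \cite{lieb}, we rank types over small domains and disregard those with few extensions. The quantification over all enlargements of the domain is taken from the rank of \cite{bls25}.

\begin{defn} For a large type $t$ over a finite $A\subseteq M$:
\begin{itemize}
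\item $\rk[t]\geq0$.
\item $\rk[t]\geq\alpha$, for $\alpha$ a limit, if $\rk[t]\geq\beta$ for all $\beta<\alpha$.
\item $\rk[t]\geq\alpha+1$ if for every finite $A'$ with $A\subseteq A'\subseteq M$ there is a large extension $t'$ of $t$, over a finite set containing $A'$, that forks over $A'$ and satisfies $\rk[t']\geq\alpha$.
\end{itemize}\end{defn}

\begin{thm}\label{tt}[Total Transcendence] Every large type has ordinal rank.\end{thm}
\begin{pf} There are only countably many large types, so some ordinal exceeds all the ordinal ranks. A type of rank $\infty$ therefore has, for each $A'$ as above, an extension of rank $\infty$ that forks over $A'$. Iterate this along finite sets exhausting $M$. The union is a type over $M$ that forks over every finite set, contrary to Proposition~\ref{locchar}.\end{pf}

\begin{cor}\label{least} If $\K$ is not $\omega$-stable, there is a large type $\theta_0$ over a finite set $a$ such that no large extension of $\theta_0$ forks over $a$.\end{cor}
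\begin{pf} Let $t$ have the least possible rank, $\alpha$, and let $a$ be a set $A'$ witnessing $\rk[t]\not\geq\alpha+1$. Take for $\theta_0$ any large extension of $t$ to $a$.\end{pf}

To control nonforking extensions we need a second generic model. Let $\PP$ be the order of conditions for the following novelty relation over $a_0$: $z$ realizes $\tp(c^*/a_0)$ and $z\notin\pcl(A)$. All pivots are now minimal over $a_0$. Given $\sigma\in\PP$, let $c_1,\dots,c_k$ be its pivots in increasing order. Let $A_0$ be the set of its variables of level $0$, and $A_i$ the set of those whose level is at most that of $c_i$. Call $\sigma$ {\it tight} if $c_i$ dominates $A_i$ over $A_{i-1}$ for every $i\geq 1$.

\begin{lemma}\label{tight}
\begin{enumerate}
\item The tight conditions are dense in $\PP$.
\item If $\sigma$ is tight and $c_{i+1},\dots,c_k$ are independent over $A_ib$, then $c_j\notin\pcl(A_{j-1}b)$ for all $j>i$. In particular, we obtain an extension of $\sigma$ by naming $b$ on the last level of $A_i$.
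\item If $\sigma$ is tight, $A=\sigma\restr\delta$, and $e$ is a tuple from $\sigma$ that is free from $b$ over $A$, then some extension of $\sigma$ realizes $\tp(b/Ae)$ below $\delta$.
\end{enumerate}\end{lemma}
\begin{pf} For the first part, consider $i=k,\dots,1$ in turn. Proposition~\ref{dom} gives $a'\supseteq A_{i-1}$ with $c_i\notin\pcl(a')$ over which $c_i$ dominates $A_i$. Move $a'$ over $A_i$ as in Lemma~\ref{insert}, and name it on the last level of $A_{i-1}$. This gives a condition. It preserves the dominations already secured, as it only enlarges their bases.

For the second part, induction on $j\geq i$ shows, by domination, that $c_{j+1},\dots,c_k$ are independent over $A_jb$. The third part follows from the second and Lemma~\ref{free}(1).\end{pf}

For $B\subseteq M$ finite, let $F_B\subseteq S_n(M)$ be the set of types that do not fork over $B$. It is closed and $B$-invariant.

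\begin{prop}\label{quext}[Quasi-unique Extension] Every closed $B$-invariant subset of $F_B$ is open in $F_B$.\end{prop}
\begin{pf} Let $C$ be the boundary in $F_B$ of such a set. Then $C$ is closed, $B$-invariant and nowhere dense in $F_B$, and we must show that it is empty. If it is not, Lemma~\ref{stack} shows that the model of cardinality $\aleph_1$ realizes, for club many countable submodels $M'$, a member of some $C(M',B')$. By Corollary~\ref{transfer}, it is enough to show that the $\PP$-generic model realizes no member of any $C(N_\delta,B')$.

Suppose that a tight condition $\sigma$ forces $\tp(e/N_\delta)\in C(N_\delta,B')$, where $e$ is from $\sigma$ and $B'\subseteq A=\sigma\restr\delta$. Identify $A$ with a subset of $M$ in such a way that $B'=B$. Then $[\tp(e/A)]$ meets $C$, and so it meets $F_B\setminus C$. Thus $\tp(e/A)$ has an extension to a finite set $Ab$ that does not fork over $B$ and is not on the list of $C$. By Lemma~\ref{tight}(3), some extension of $\sigma$ contains such a $b$ below $\delta$, a contradiction.\end{pf}

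To explain the name, apply the proposition to the closure of the orbit of a type $q\in F_B$. Once finitely many parameters are added, the only extensions that remain in $F_B$ are limits of conjugates of $q$. We use this to extract a well-behaved type from Corollary~\ref{least}.

\begin{prop}\label{generic} Suppose that $\K$ is not $\omega$-stable. There is a large type $\theta$ over a finite $B\subseteq M$ with the following properties, where a realization $e$ of $\theta$ is called {\em generic} over a finite $b\supseteq B$ if $\tp(e/b)$ is large.
\begin{enumerate}
\item If $e$ is generic over $b$, then $\tp(e/b)$ does not fork over $B$.
\item {\rm [Symmetry]} If $e$ is generic over $b$ and $e'$ is generic over $be$, then $e$ is generic over $be'$.
\end{enumerate}\end{prop}
\begin{pf} Take $\theta_0$ and $a$ from Corollary~\ref{least}. Let $P$ be the set of types in $[\theta_0]$ all of whose finite restrictions are large. It is nonempty, closed and $a$-invariant. Proposition~\ref{cover} gives $e$ with $\tp(e/M)\in P$ and a tuple $\bar d$, independent over $M$, that dominates $e$ over a finite $a_1\supseteq a$.

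Let $Y$ be the set of extensions of $\tp(e\bar d/a_1)$ to $M$ in which $\bar d$ remains independent. It is closed, and $Y\subseteq F_{a_1}$ by Lemma~\ref{free}(3). The members of $Y$ whose restriction to $e$ is in $P$ form a closed $a_1$-invariant set. By Proposition~\ref{quext}, this set contains $Y\cap[\Theta]$, where $\Theta=\tp(e\bar d/B)$ for some finite $B\supseteq a_1$. Put $\theta=\tp(e/B)$. The first assertion holds by the choice of $\theta_0$.

We claim that a realization $e$ of $\theta$ is generic over $b$ if and only if it extends to a realization $e\bar d$ of $\Theta$ with $\bar d$ independent over $b$. If $e$ is generic, this follows from the first assertion and Lemma~\ref{free}(1). Conversely, given $\bar d$, we may assume $b\subseteq M$. Repeated use of (\ref{ext}) extends $\tp(e\bar d/b)$ to a member of $Y\cap[\Theta]$, so $\tp(e/b)$ has an extension in $P$.

For symmetry, take realizations $e\bar d$ and $e'\bar d'$ of $\Theta$ with $\bar d$ independent over $b$ and $\bar d'$ independent over $be$. Move $\bar d$ over $be$ so that $\bar d'$ is independent over $be\bar d$. Then $\bar d\bar d'$ is independent over $b$. As $\bar d'$ dominates $e'$ over $B$, the tuple $\bar d$ is independent over $be'$, and the claim applies.\end{pf}

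\section{\large\textnormal{CATEGORICITY AND $\omega$-STABILITY}}\label{secmain}

Assume, toward a contradiction, that $\K$ is not $\omega$-stable, and fix $\theta$ and $B$ as in Proposition~\ref{generic}. Call a sequence $e_1,\dots,e_n$ of realizations of $\theta$ {\it generic} over $b$ if each $e_i$ is generic over $be_{<i}$. By symmetry, this does not depend on the order of the sequence. Moreover, any tuple $b'$ can be moved over $b$ so that the sequence remains generic over $bb'$. Genericity over an infinite set means genericity over each finite subset containing $B$.

Let $X$ be the set of types over $M$ of generic realizations of $\theta$. These are the condensation points of $[\theta]$, so $X$ is perfect and $[\theta]\setminus X$ is countable. Let $X_2$ be the set of types over $M$ of generic pairs, and let $\pi:X_2\to X\times X$ be the restriction map. Both $X$ and $X_2$ are closed and $B$-invariant. Their members do not fork over $B$; for $X_2$ this uses Lemma~\ref{free}(2). A {\it pair type} over a finite $A\supseteq B$ is the type over $A$ of a pair that is generic over $A$. If $A\subseteq M$, every pair type over $A$ extends to a member of $X_2$.

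\begin{lemma}\label{distinct} The image of $\pi$ is disjoint from the diagonal.\end{lemma}
\begin{pf} The preimage of the diagonal is closed and $B$-invariant, and hence open by Proposition~\ref{quext}. Suppose it is nonempty. Then there is a pair type $r$ over some $A$ with this property: whenever a realization of $r$ is generic over a finite $b\supseteq A$, its two members have the same type over $b$.

Let $(e_0,e_1)$ realize $r$. Since $X$ is perfect, $\tp(e_1/Ae_0)$ has distinct large extensions $t$ and $t'$ over some $b\supseteq Ae_0$. Realize them by a pair $(e,e')$ generic over $b$. By symmetry, $e_0$ is generic over $Aee'$, so $\tp(e_0/Aee')$ has a realization $e_2$ that is generic over $bee'$. Both $(e_2,e)$ and $(e_2,e')$ realize $r$ and are generic over $b$. Hence $t=\tp(e_2/b)=t'$, a contradiction.\end{pf}

For a pair type $r$ over a finite $A\subseteq M$, let $C_r$ be the closure of $\pi([r]\cap X_2)$. It is an $A$-invariant subset of $X\times X$. Call $r$ {\it separated} if $C_r$ misses the diagonal. This property is unaffected by interchanging the members of the pair. We next show that separated types over one fixed base occur in arbitrarily small neighborhoods.

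\begin{prop}\label{sep} There are finite sets $B\subseteq B_1\subseteq B_2\subseteq M$ and a large type $t_*\supseteq\theta$ over $B_2$ with the following property. For every large extension $t$ of $t_*$ to a finite set $b$, some pair of realizations of $t$ is generic over $b$ and has a separated type over $B_1$.\end{prop}
\begin{pf} Suppose not. Then for every finite $A$ with $B\subseteq A\subseteq M$, and every nonempty open $V\subseteq X$, there is a large $t\supseteq\theta$ over a finite $b\supseteq A$ such that $[t]\cap X\subseteq V$ and no pair of realizations of $t$ that is generic over $b$ has a separated type over $A$.

Let $B=A_0\subseteq A_1\subseteq\cdots$ be finite sets with union $M$. We construct an increasing sequence of pair types $r_n$ over $A_n$, none of them separated. The preceding paragraph, with $A=A_0$ and $V=X$, provides $r_0$. Given $r_n$, let
$$V=\{q\in X\,|\,(q,q)\in C_{r_n}\}.$$
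This set is nonempty, closed and $A_n$-invariant, so it is open by Proposition~\ref{quext}. Choose $t$ as above for $A_{n+1}$ and $V$. Since $[t]\times[t]$ meets $C_{r_n}$, there is $p\in[r_n]\cap X_2$ with $\pi(p)\in[t]\times[t]$. Put $r_{n+1}=p\restr A_{n+1}$.

As $r_n$ is not separated, the two members of a realization of $r_n$ have the same type over $A_n$. So $\bigcup_nr_n$ is a member of $X_2$ that $\pi$ sends to the diagonal, contrary to Lemma~\ref{distinct}.\end{pf}

Fix $B_1$, $B_2$ and $t_*$. List the sets $C_r\cup C_r^{-1}$, for $r$ a separated pair type over $B_1$, as $(D_k\,|\,k<\omega)$, allowing repetitions. These sets are closed, symmetric, $B_1$-invariant, and disjoint from the diagonal. For $q,q'\in X$, define
$$m(q,q')=\min\{k\,|\,(q,q')\in D_k\},$$
with $m(q,q')=\infty$ if there is no such $k$. All of this can be transported to any countable model $M'$ and any copy $B'\subseteq M'$ of $B_1$. If $e$ and $e'$ are each generic over $M'$, we write $m_{M',B'}(e,e')$ for the value of the transported function on their types over $M'$. This is the invariant that will distinguish our two models.

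In the first model, it is finite on an uncountable set. The construction duplicates one tuple at a time, a device familiar from \cite{balas}.

\begin{prop}\label{first} The model of cardinality $\aleph_1$ contains a copy $B'$ of $B_1$ such that, for club many countable submodels $M'$, there is an uncountable set of tuples generic over $M'$ in which $m_{M',B'}(e,e')<\infty$ whenever $e\neq e'$.\end{prop}
\begin{pf} Consider the novelty relation ``$z$ realizes $t_*$ and is generic over $A$'' over $B_2$. We force with those conditions in which any two pivots have a separated type over $B_1$. Call a set of tuples with this property {\it good}.

Suppose that $e$ belongs to a finite good set of realizations of $t_*$, and that $e$ is generic over a finite $b\supseteq B_2$ containing all the other members. By Proposition~\ref{sep} and homogeneity, $\tp(e/b)$ has a realization $e'$ such that $(e,e')$ is generic over $b$ and has a separated type over $B_1$. We call $e'$ a {\it duplicate} of $e$ over $b$. The set remains good when $e'$ is added. In particular, we can duplicate the last pivot of a condition, make the duplicate generic over the whole condition by moving it over $B_2$ and the pivots, and place it on any later level.

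We check the chain condition. Among uncountably many conditions there are two, $\sigma$ and a later one $\tau$, that are aligned over some $\rho$ and whose sequences of pivots outside $\rho$ have the same type over the set $A$ of variables of $\rho$. Let $\bar e=e_1\dots e_n$ be this sequence for $\tau$. It is generic over $A$. For $i=1,\dots,n$, let $e_i'$ be a duplicate of $e_i$ over
$$A\cup\{e_j\,|\,j\neq i\}\cup\{e_j'\,|\,j<i\}.$$
This is possible by symmetry. Then $\bar e\bar e'$ is generic over $A$, it forms a good set together with the pivots of $\rho$, and $\tp(\bar e'/A)=\tp(\bar e/A)$.

Move $\bar e'$ over $A\bar e$ so that it is generic over all of $\tau$. By symmetry, each $e_i$ is then generic over $\bar e'$ together with the variables of $\tau$ of lower level. Extend $A\bar e'$ to a realization of $\sigma$, and move that realization over $A\bar e'$ as in Lemma~\ref{insert}. This gives a common extension of $\sigma$ and $\tau$.

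The rest of the proof of Proposition~\ref{chain} applies unchanged. In the generic model the pivots form an uncountable good set $I$, and for every $\delta$ any two pivots not contained in $N_\delta$ form a generic pair over $N_\delta$. With constants for $B_1$ and a predicate for $I$, Corollary~\ref{transfer} gives a set with the same properties, for club many $M'$, in the model of cardinality $\aleph_1$. The members of this set that are not contained in $M'$ are as required, by the definition of $C_r$.\end{pf}

The second model will be $\PP$-generic. The types it realizes behave somewhat like a Luzin set:

\begin{lemma}\label{luzin} Let $W\subseteq X\times X$ be a dense open $B_1$-invariant set in the ground model. Then $\PP$ forces the following. If $B'\subseteq N_\delta$ is a copy of $B_1$, and $Z$ and $Z'$ are uncountable subsets of $X(N_\delta,B')$ whose members are realized in $N$, then $Z\times Z'$ meets $W(N_\delta,B')$.\end{lemma}
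\begin{pf} Suppose that $\sigma$ decides $\delta$ and $B'$, with $B'\subseteq\sigma\restr\delta$, and forces that $Z$ and $Z'$ are as described. Identify $B'$ with $B_1$. For $\alpha\geq\delta$, only countably many extensions of $\theta$ to $N_\alpha$ fail to be generic. So each of $Z$ and $Z'$ has a member with a realization in $N$ that is generic over $N_\alpha$. Choose a tight extension $\sigma_\alpha$ of $\sigma$ containing tuples $e_\alpha$ and $e_\alpha'$ that it forces to be such realizations, for $Z$ and $Z'$ respectively.

Take $\alpha<\beta$ such that $\sigma_\alpha$ and $\sigma_\beta$ are aligned over some $\rho$, and put $e=e_\alpha$ and $e'=e_\beta'$. Let $A$ be the set of variables of $\rho$, and let $A^-=\rho\restr\delta$. Let $U$ and $U'$ consist of the remaining variables of $\sigma_\alpha$ and $\sigma_\beta$, and let $\bar d$ and $\bar d'$ list their pivots. Notice:
\begin{itemize}
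\item[$(*)$] In any realization of $\sigma_\alpha$ in which $\bar d$ is independent over a finite $b\supseteq A$, the tuple $e$ is generic over $b$. The same holds for $\sigma_\beta$, $\bar d'$ and $e'$.
\end{itemize}
Indeed, Lemma~\ref{tight}(2) allows us to name $b$ on the last level of $\rho$.

In particular, $\tp(e/A)$ and $\tp(e'/A)$ are large. Regard $A$ as a subset of $M$. Since $W$ is dense and open, these types have large extensions $t$ and $t'$, over a finite $b\supseteq A$, with $([t]\times[t'])\cap X^2\subseteq W$. By Proposition~\ref{generic}(1) and Lemma~\ref{free}(1), we can realize $\sigma_\alpha$ over $A$ so that $e$ realizes $t$ and $\bar d$ is independent over $b$. Do the same for $\sigma_\beta$ and $t'$, and then move $U'$ over $b$ so that $\bar d'$ is independent over $bU$. By Lemma~\ref{tight}(2), $AUU'$ realizes a common extension $\tau$ of $\sigma_\alpha$ and $\sigma_\beta$, and $\tau$ is tight.

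We have to transfer $b$ to a position below $\delta$. By $(*)$, $e'$ is generic over $bU$, so $(e,e')$ is generic over $b$. By Proposition~\ref{generic}(1) and Lemma~\ref{free}(2), $ee'$ is free from $b$ over $A^-$. Lemma~\ref{tight}(3) now gives an extension of $\tau$ that realizes $\tp(b/A^-ee')$ below $\delta$. As $W$ is $B_1$-invariant, this extension forces the types of $e$ and $e'$ over $N_\delta$ to form a pair in $W(N_\delta,B')$.\end{pf}

The conclusion of the lemma quantifies over uncountable sets, so it cannot be brought back to the ground model as it stands. We force a partition that witnesses the part we need. Forcing partitions by finite approximations is a method of \cite{ars}, and the use of a Cohen real to secure a chain condition goes back to \cite{roit}.

\begin{prop}\label{second} In the model of cardinality $\aleph_1$, the following holds for club many countable submodels $M'$ and all copies $B'\subseteq M'$ of $B_1$. The tuples generic over $M'$ can be partitioned into countably many sets on each of which $m_{M',B'}$ is identically $\infty$.\end{prop}
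\begin{pf} For $O\subseteq\omega$, let $\Psi_O$ say that the structure is an uncountable model and that, for club many $M'$ and all $B'$, there is such a partition into sets on which $m_{M',B'}$ takes no value in $O$. This can be written as a sentence of $\lwow(\aaq)$, depending on $O$ in a Borel way. Use a binary relation to index the models $M'$ by elements, and countably many further relations to give the pieces of the partitions.

It suffices to find $O$ such that $\Psi_O$ and $\Psi_{\omega\setminus O}$ are both satisfiable. By categoricity both then hold in expansions of the same model, and we take common refinements. By Fact~\ref{bkmfact} the existence of such an $O$ is a $\Sigma^1_1$ statement, so we may verify it in a Cohen extension. The complement of a Cohen real is a Cohen real. Using Fact~\ref{bkmfact} once more, we are reduced to showing that if $O$ is Cohen over $V$, then $\Psi_O$ has a model in some forcing extension of $V[O]$.

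Working in $X\times X$, put
$$R_k=\inte(D_k)\setminus\bigcup_{j<k}D_j,\qquad R_\infty=X^2\setminus\overline{\bigcup_{k<\omega}R_k},\qquad W=R_\infty\cup\bigcup_{k<\omega}R_k.$$
These sets are open, symmetric and $B_1$-invariant, and $W$ is dense. For finite $k$, we have $m=k$ on $R_k$, and a pair outside $R_k$ with $m=k$ lies on the boundary $\partial D_k$.

Let $G$ be $\PP$-generic over $V[O]$, with generic model $N$, so that $O$ is Cohen over $V[G]$. For each $\xi=(\delta,B')$ with $B'\subseteq N_\delta$ a copy of $B_1$, let $Z_\xi$ be the set of members of $X(N_\delta,B')$ realized in $N$. We use the names $m$, $W$, $D_k$ and $R_k$ for the copies associated with each $\xi$ as well. Let ${\mathbb H}_O$ consist of the finite partial functions
$$h:\{(\xi,q)\,|\,q\in Z_\xi\}\to\omega$$
such that $h(\xi,q)=h(\xi,q')$ and $q\neq q'$ imply $(q,q')\in W$ and $m(q,q')\notin O$. A new point can always be given a new value, so a generic function is total. It witnesses $\Psi_O$, provided $\omega_1$ is preserved.

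It remains to show, in $V[G]$, that Cohen forcing followed by ${\mathbb H}_{\dot O}$ is ccc. Regard Cohen conditions as initial segments $o\in2^{<\omega}$ of the characteristic function of $O$. The iteration has a dense set of conditions $(o,h)$ in which $o$ is defined, and equal to $0$, at every finite value $m(q,q')$ arising from $h$ as above. Take uncountably many of them, $(o,h_\alpha)$, with the same $o$, of length $n$.

We may assume that the domains form a $\Delta$-system and that the $h_\alpha$ agree on its root. List the remaining points as $(\xi_i^\alpha,q_i^\alpha)$, $i<l$, where $l$ and the value of $h_\alpha$ at the $i$th point do not depend on $\alpha$. By a second use of the $\Delta$-system lemma, we may assume for each $i$ that $\xi_i^\alpha$ either does not depend on $\alpha$ or occurs only in $h_\alpha$. In the first case the types $q_i^\alpha$ are distinct for distinct $\alpha$.

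Call $(i,j)$ {\it relevant} if $\xi_i^\alpha$ and $\xi_j^\alpha$ are equal and independent of $\alpha$, and $h_\alpha$ has the same value at the $i$th and $j$th points. We allow $i=j$. Only the pairs $(q_i^\alpha,q_j^\beta)$ with $(i,j)$ relevant can make two of the conditions incompatible. Refining once more, we find, for the indices involved, basic open sets $V_i\ni q_i^\alpha$ that do not depend on $\alpha$ and satisfy:
\begin{itemize}
\item $V_i\times V_i$ is disjoint from $D_0,\dots,D_{n-1}$;
\item if $(i,j)$ is relevant and $i\neq j$, then $V_i\times V_j$ is contained in $R_\infty$ or in some $R_k$ with $o(k)=0$.
\end{itemize}

The set $W_n=W\setminus\bigcup_{k<n}\partial D_k$ is dense, open and $B_1$-invariant, and comes from the ground model. Let $(i,j)$ be relevant, and let $S$ and $S'$ be uncountable sets of indices. Apply Lemma~\ref{luzin} to the sets $\{q_i^\alpha\,|\,\alpha\in S\}$ and $\{q_j^\beta\,|\,\beta\in S'\}$, after removing from each the countably many members that are not condensation points of it. Since $W_n$ is open, $S$ and $S'$ can be shrunk to uncountable sets such that $(q_i^\alpha,q_j^\beta)\in W_n$ for all $\alpha\in S$ and $\beta\in S'$. Do this for each relevant pair in turn, and then choose distinct $\alpha\in S$ and $\beta\in S'$.

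Consider $k=m(q_i^\alpha,q_j^\beta)$ for a relevant $(i,j)$. If $i=j$, then $k\geq n$ by the choice of $V_i$. If $V_i\times V_j\subseteq R_\infty$, then $k\geq n$, because the pair avoids $\partial D_0,\dots,\partial D_{n-1}$. In the remaining case $o(k)=0$. So if $o'$ extends $o$ by sufficiently many zeros, $(o',h_\alpha\cup h_\beta)$ is a common extension.\end{pf}

Putting the two propositions together, we obtain the main result.

\begin{thm}\label{main} If the class of atomic models of a complete theory in a countable language is $\aleph_1$-categorical, then it is $\omega$-stable.\end{thm}
\begin{pf} Otherwise, take $B'$ from Proposition~\ref{first}, and take $M'\supseteq B'$ in the clubs given by Propositions~\ref{first} and~\ref{second}. Two members of the uncountable set given by the first lie in the same piece of the partition given by the second. On this pair $m_{M',B'}$ is both finite and infinite.\end{pf}

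\section{\large\textnormal{ABSOLUTENESS}}

We now drop the standing assumption of categoricity. With Theorem~\ref{main} in hand, what remains is the standard theory of $\omega$-stable atomic classes (see \cite{sh87a}, \cite{baldwinbk} and \cite{baldabs}). We include the short arguments. Call a model $N$ {\it rich} if it realizes every member of $S_1(Ma)$ whenever $M\prec N$ is countable and $a$ is a tuple from $N$.

\begin{lemma}\label{rich} Any two rich models of cardinality $\aleph_1$ are isomorphic. If $\K$ is $\omega$-stable, then its countable models have the amalgamation property, and there is a rich model of cardinality $\aleph_1$.\end{lemma}
\begin{pf} An elementary embedding of a countable model $M$ into a rich model can be extended, one element at a time, to any countable $M'\succ M$. Uniqueness follows by a back-and-forth argument.

Assume $\omega$-stability. The stabilizer of a type $\tp(e/M)$ is a closed subgroup of $\Aut(M)$ of countable index. It is therefore open, and contains some $\Aut(M/A)$ with $A$ finite. So for $b$ in $M$, $\tp(eb)$ depends only on $\tp(b/A)$. Given countable $M_1,M_2\succ M$, with $e$ from $M_1$ and $b$ from $M_2$, assign to $eb$ the type of $eb'$, where $b'\subseteq M$ realizes $\tp(b/A)$. This does not depend on $A$ or $b'$, and defines a countable atomic set that amalgamates $M_1$ and $M_2$ over $M$.

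Each space $S_1(Ma)$ is countable and Polish, so its isolated points are dense. An isolated point is realized in every model containing $Ma$. By realizing isolated points one after another, we find inside any model containing $Ma$ a countable submodel, containing $Ma$, that embeds over $Ma$ in all such models. Amalgamating over it, we see that every member of $S_1(Ma)$ extends to any countable model containing $Ma$. Hence the union of a strictly increasing continuous $\omega_1$-chain of countable models, in which $M_{\alpha+1}$ realizes all of $S_1(M_\alpha)$, is rich.\end{pf}

\begin{cor}\label{char} The class $\K$ is $\aleph_1$-categorical if and only if every model of cardinality $\aleph_1$ is rich. In that case its countable models have the amalgamation property.\end{cor}

To pass to arbitrary sentences we use a ZFC theorem of Keisler and Shelah (\cite{sh48}; see Chapter 6 of \cite{baldwinbk}).

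\begin{fact}\label{reduce} If a sentence of $\lwow$ has exactly one model of cardinality $\aleph_1$, then that model has an expansion by countably many $\lwow$-definable relations that is an atomic model of its first-order theory.\end{fact}

\begin{thm}\label{absolute} The set of codes of $\aleph_1$-categorical sentences of $\lwow$ is $\Sigma^1_2$, provably in ZFC. Consequently, a sentence of $\lwow$ is $\aleph_1$-categorical in $V$ if and only if it is so in any given forcing extension of $V$, or in any given inner model of ZFC containing a code for it.\end{thm}
\begin{pf} We claim that $\psi$ is $\aleph_1$-categorical if and only if there are a complete theory $T$ in a countable expansion of its language, and $\lwow$-definitions of the new symbols, such that:
\begin{enumerate}
\item $\psi$ has an uncountable model;
\item every uncountable model of $\psi$, when expanded according to these definitions, is an atomic model of $T$;
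\item every atomic model of $T$ of cardinality $\aleph_1$ is rich.
\end{enumerate}
These conditions are sufficient by Lemma~\ref{rich}. They are necessary by Fact~\ref{reduce}, Corollary~\ref{char} and the L\"owenheim--Skolem theorem. Here we use that any two atomic models of $T$ are $L_{\infty,\omega}$-equivalent, so that all of them satisfy $\psi$ and the definitions.

The first condition asserts the satisfiability of a sentence of $\lwow(\aaq)$. The other two assert unsatisfiability; for the third, add predicates for $M$ and $a$ and relations coding an omitted type. All three sentences depend on the data in a Borel way. By Fact~\ref{bkmfact} the whole statement is $\Sigma^1_2$, and Shoenfield's absoluteness theorem applies.\end{pf}

Shelah's example shows that the absoluteness of $\aleph_1$-categoricity does not extend to abstract elementary classes. In our argument the special nature of atomic classes is most visible in Theorem~\ref{tt} and Proposition~\ref{sep}, where a union of types over finite sets is taken to be a type over a model. In one respect the result of \cite{sh87a} still says more than Theorem~\ref{main}: when $2^{\aleph_0}<2^{\aleph_1}$, an atomic class that has an uncountable model and is not $\omega$-stable has $2^{\aleph_1}$ models of cardinality $\aleph_1$. We have shown in ZFC that it has at least two, and we do not know whether the larger number can be reached without an assumption on cardinal arithmetic.

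\begin{thebibliography}{99}

\bibitem{ars} U. Abraham, M. Rubin, and S. Shelah. On the consistency of some partition theorems for continuous colorings, and the structure of $\aleph_1$-dense real order types. {\it Annals of Pure and Applied Logic}, 29:123--206, 1985.

\bibitem{baldwinbk} J. T. Baldwin. {\it Categoricity}. University Lecture Series 50. American Mathematical Society, 2009.

\bibitem{baldabs} J. T. Baldwin. Amalgamation, absoluteness, and categoricity. In {\it Proceedings of the 11th Asian Logic Conference}. World Scientific, 2012.

\bibitem{bala} J. T. Baldwin and P. B. Larson. Iterated elementary embeddings and the model theory of infinitary logic. {\it Annals of Pure and Applied Logic}, 167:309--334, 2016.

\bibitem{balas} J. T. Baldwin and M. C. Laskowski. Henkin constructions of models with size continuum. {\it Bulletin of Symbolic Logic}, 25:1--33, 2019.

\bibitem{bls16} J. T. Baldwin, M. C. Laskowski, and S. Shelah. Constructing many atomic models in $\aleph_1$. {\it Journal of Symbolic Logic}, 81:1142--1162, 2016.

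\bibitem{bls24} J. T. Baldwin, M. C. Laskowski, and S. Shelah. When does $\aleph_1$-categoricity imply $\omega$-stability? {\it Model Theory}, 3, 2024.

\bibitem{bls25} J. T. Baldwin, M. C. Laskowski, and S. Shelah. An analogue of U-rank for atomic classes. Preprint, 2025.

\bibitem{bkm} J. Barwise, M. Kaufmann, and M. Makkai. Stationary logic. {\it Annals of Mathematical Logic}, 13:171--224, 1978.

\bibitem{frko} S.-D. Friedman and M. Koerwien. On absoluteness of categoricity in abstract elementary classes. {\it Notre Dame Journal of Formal Logic}, 52:395--402, 2011.

\bibitem{lash} M. C. Laskowski and S. Shelah. A strong failure of $\aleph_0$-stability for atomic classes. {\it Archive for Mathematical Logic}, 58:99--118, 2019.

\bibitem{lieb} M. J. Lieberman. Rank functions and partial stability spectra for tame abstract elementary classes. arXiv preprint, January 2010.

\bibitem{roit} J. Roitman. Adding a random or a Cohen real: topological consequences and the effect on Martin's axiom. {\it Fundamenta Mathematicae}, 103:47--60, 1979.

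\bibitem{sh48} S. Shelah. Categoricity in $\aleph_1$ of sentences in $L_{\omega_1,\omega}(Q)$. {\it Israel Journal of Mathematics}, 20:127--148, 1975.

\bibitem{sh87a} S. Shelah. Classification theory for nonelementary classes, I. The number of uncountable models of $\psi\in L_{\omega_1,\omega}$. Part A. {\it Israel Journal of Mathematics}, 46:212--240, 1983.

\bibitem{sh88} S. Shelah. Classification of nonelementary classes, II. Abstract elementary classes. In J. T. Baldwin, editor, {\it Classification Theory}, pages 419--497. Springer, 1987.

\end{thebibliography}

\end{document}
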